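\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\N{{\mathbb N}}
\def\cN{{\mathcal N}}\def\cM{{\mathcal M}}\def\cF{{\mathcal F}}\def\cU{{\mathcal U}}
\def\tr{{\mathrm{tr}}}\def\Tr{{\mathrm{Tr}}}\def\HS{{\mathrm{HS}}}
\def\End{{\mathrm{End}}}\def\Ad{{\mathrm{Ad}}}\def\NC{{\mathrm{NC}}}
\def\odd{{\mathrm{odd}}}

\begin{document}
\title{Magic Unitaries, Polishable Groups and Relative Fundamental Groups of Hyperfinite Subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The relative fundamental group of a subfactor records which of its amplifications are isomorphic to it. We prove that, for each integer $n\ge5$, the relative fundamental groups of hyperfinite subfactors with index $n$ and principal graph $A_\infty$ are exactly the Polishable subgroups of the positive reals. The same groups are exactly those of irreducible hyperfinite subfactors of any given real index at least $100$.
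\end{abstract}

\section{Introduction}

A subfactor $N\subset M$ of finite Jones index \cite{J} has the same standard invariant as all of its amplifications $N^t\subset M^t$. Its \emph{relative fundamental group} $\cF(N\subset M)$ consists of those $t\in\R_+$ for which the two inclusions are isomorphic. For a hyperfinite subfactor with amenable standard invariant, this group is $\R_+$ by Popa's classification \cite{P1}. We consider the problem of deciding which groups occur for hyperfinite subfactors in general. This is the counterpart for subfactors of the problem of Murray and von Neumann on fundamental groups of factors.

Bisch, Nicoara and Popa \cite{BNP} found irreducible hyperfinite subfactors of index 6 with trivial relative fundamental group. Brothier and Vaes \cite{BV} realized all countable subgroups of $\R_+$ and many uncountable ones, again at index 6. Both works use subfactors of the form $R^H\subset R\rtimes K$, whose isomorphisms are controlled by rigidity of group actions.

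No group action is available when the principal graph is $A_\infty$, that is, when the standard invariant is the Temperley--Lieb--Jones one. Even non-uniqueness of such hyperfinite subfactors was established only very recently. Bisch and Nicoara \cite{BN} obtained a continuum of them at every integer index $n\ge5$ and, using the work of Wan and Wu \cite{WW}, at every real index $\lambda\ge20$. They separate these by central sequence angles, which do not change under amplification. To our knowledge, no proper subgroup of $\R_+$ has been realized in the $A_\infty$ case.

Our main result, Theorem \ref{MT}, solves the problem at every integer index $n\ge5$ with principal graph $A_\infty$: a subgroup of $\R_+$ occurs if and only if it is Polishable. Theorem \ref{RT} gives the same answer for irreducible hyperfinite subfactors of every real index $\lambda\ge100$. Polishability is necessary for arbitrary subfactors with separable predual, so this class of groups cannot be enlarged.

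Our towers of commuting squares are built from the magic unitaries that Bisch and Nicoara associate with $PSL_2(\Z)$. The ideas of using rapidly increasing primes to get a spectral gap, and topological generation to compute the standard invariant, are also taken from \cite{BN}. Producing fundamental groups from measure scaling symmetries of an ergodic action is a method of Popa and Vaes \cite{PV}, used for subfactors in \cite{BV}; such symmetries were studied by Aaronson \cite{A}. What we add on the subfactor side is an expansion estimate for finite rank operators. It shows that an isomorphism must preserve the sizes of the matrix algebras in the tower asymptotically, and this detects amplification.

\section{A Polishable group and an infinite measure space}

\begin{definition}
A subgroup $F\subset\R_+$ is \emph{Polishable} if it has a Polish group topology for which the inclusion into $\R_+$ is continuous.
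\end{definition}

We fix such an $F$ and put $L=\log F$. We write $L$ as a quotient of a group of $\ell^1$ type, as is done for general abelian Polish groups in \cite{GP}, and let the latter group act on a measure space.

Take a complete invariant metric $d$ on $L$ and put $\|t\|=d(t,0)+|t|$. Let $(t_i)_{i\ge1}$ list every element of a countable dense subgroup of $L$ infinitely often. Put $\ell_i=2+\lfloor1/\|t_i\|\rfloor$ if $t_i\ne0$, and $\ell_i=2$ otherwise. Let $I_i=\{0,\dots,\ell_i-1\}$ and define a measure on $\Z$ by
\[
\eta_i(\{k\})=e^{kt_i}\Big/\sum_{j\in I_i}e^{jt_i}.
\]
Since $\eta_i(I_i)=1$, we have the restricted product measure $\eta$ on
\[
Y=\{y\in\Z^\N\mid y_i\in I_i\text{ for all but finitely many }i\}.
\]
It is infinite and $\sigma$-finite. Let $G$ be the countable group of finitely supported $g\in\Z^\N$ with $\sum_i g_it_i=0$. It acts on $Y$ by translations and preserves $\eta$. We also put
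\[
H=\Big\{a\in\Z^\N\ \Big|\ \sum_i|a_i|/\ell_i<\infty\Big\}.
\]

\begin{lemma}\label{LY}
\begin{enumerate}
\item The action of $G$ on $Y$ is ergodic.
\item For $a\in H$, the series $\chi(a)=\sum_i a_it_i$ converges absolutely, and $\chi(H)=L$. Translation by $a$ is an automorphism of $Y$ modulo null sets, and it multiplies $\eta$ by $e^{\chi(a)}$.
\item If $a\in\Z^\N$ and both $Y\cap(Y-a)$ and $Y\cap(Y+a)$ have positive measure, then $a\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f\in L^\infty(Y)$ be invariant. For $a\in\Z^\N$ supported in $[1,k]$, let $Y(a,k)$ be the set of $y$ with $y_i=a_i$ for $i\le k$ and $y_i\in I_i$ for $i>k$. These sets have positive measure and cover $Y$.

The exchange of two coordinates $i,j$ with $t_i=t_j$ is piecewise a translation by $G$, so it preserves $f$. Such exchanges move any finite set of coordinates beyond $k$ to a disjoint one. The Hewitt--Savage argument therefore shows that $f$ is a constant $c(a)$ on $Y(a,k)$. This constant does not depend on $k$, since $0\in I_i$.

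We have $c(a+g)=c(a)$ for $g\in G$. Let $\delta_i$ be the $i$th unit vector. Since $1\in I_i$, we also have $c(a+\delta_i)=c(a)$ for $i$ beyond the support of $a$. For every $j$, there are arbitrarily large $i$ with $\delta_j-\delta_i\in G$. Hence $c(a+\delta_j)=c(a)$, and $f$ is constant.

(2) Let $a\in H$. All but finitely many $i$ with $a_i\ne0$ satisfy $\ell_i\ge3$, and hence $\ell_i\|t_i\|\le3$. Thus $\sum_i|a_i|\|t_i\|<\infty$, and the series converges both in $L$ and in $\R$. Conversely, every element of $L$ is a sum of nonzero $t_i$ with distinct indices and summable norms. We have $1/\ell_i\le\|t_i\|$ for such $i$, so $\chi(H)=L$.

Put $J_i=I_i\cap(I_i-a_i)$. When $\ell_i|t_i|\le3$, each point of $I_i$ has mass at most $e^3/\ell_i$. We thus have
\begin{equation}\label{BC}
\sum_i\eta_i(I_i\setminus J_i)<\infty,\qquad
\sum_i\eta_i(I_i\setminus(J_i+a_i))<\infty.
\end{equation}
By the Borel--Cantelli lemma, translation by $a$ is a bijection between two conull subsets of $Y$. Consider a set on which the first $k$ coordinates are prescribed and $y_i\in J_i$ for $i>k$. Translation multiplies its measure by $\prod_ie^{a_it_i}$. These sets determine the measure, so the assertion follows.

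(3) The second Borel--Cantelli lemma gives (\ref{BC}). The two sets appearing there are the two end segments of $I_i$ of length $\min(|a_i|,\ell_i)$. Since $\eta_i(\{k\})$ is monotone in $k$, one of them has measure at least $\min(|a_i|/\ell_i,1)$. Hence $a\in H$.
\end{proof}

\section{A sequence of magic unitaries and a subfactor of integer index}

We fix an integer $n\ge5$. We write $\tr$ for a normalized trace.

\begin{definition}
A \emph{magic unitary} on a Hilbert space $K$ is an $n\times n$ matrix $u=(u_{ij})$ of projections on $K$ whose rows and columns all sum to $1$. For magic unitaries $w$ and $u$, we put $(w*u)_{ij}=\sum_kw_{ik}\otimes u_{kj}$. If $\dim K<\infty$, we put $\Ad(u)_{ij}(y)=\sum_bu_{ib}yu_{jb}$ for $y\in\End(K)$.
\end{definition}

Both $w*u$ and $\Ad(u)$ are magic unitaries, where $\End(K)$ has the trace inner product. We have
\begin{equation}\label{Ad}
\Ad(w*u)_{ij}(y\otimes y')=\sum_{k,l}w_{ik}yw_{jl}\otimes\Ad(u)_{kl}(y').
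\end{equation}

Let $\Lambda=PSL_2(\Z)=\Z_2*\Z_3$, with generators $\gamma_2,\gamma_3$ of orders $2,3$. Following \cite{BN}, we attach a magic unitary $u(\pi)$ to a unitary representation $\pi$ of $\Lambda$. For $i,j\in\{1,2\}$, its entry is the spectral projection of $\pi(\gamma_2)$ for $(-1)^{j-i}$. For $i,j\in\{3,4,5\}$, it is that of $\pi(\gamma_3)$ for $\omega^{j-i}$, where $\omega$ is a primitive cube root of unity. The remaining entries are $\delta_{ij}$. Note that $\Ad(u(\pi))=u(\Ad\,\pi)$.

For a prime $p\ge5$, let $\pi_p$ be the Steinberg representation of $PSL_2(\mathbb F_p)$, regarded as one of $\Lambda$. It is irreducible of dimension $p$. Its character has modulus at most $1$ on the nontrivial elements of $PSL_2(\mathbb F_p)$, so $\tr\circ\pi_p$ converges to the canonical trace of $\Lambda$ as $p\to\infty$.

For multi-indices $i,b$ of length $k$, we write $u_{ib}=u_{i_1b_1}\cdots u_{i_kb_k}$. A vector $\zeta\in(\C^n)^{\otimes k}$ is \emph{fixed} by $u$ if $\sum_bu_{ib}\zeta_b=\zeta_i1$ for all $i$. Let $\NC_k$ be the space of vectors fixed by all magic unitaries. We use the following known facts.

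\begin{itemize}
\item[(F1)] There is $\kappa>0$ such that $\sum_{j=2,3}\|\pi(\gamma_j)\xi-\xi\|^2\ge\kappa\|\xi\|^2$ whenever $\pi$ factors through a congruence quotient and $\xi$ is orthogonal to the invariant vectors. This is a consequence of Selberg's theorem \cite[Chapter 4]{L}.
\item[(F2)] A nontrivial irreducible representation of $PSL_2(\mathbb F_p)$ has dimension at least $(p-1)/2$. This is due to Frobenius.
\item[(F3)] The space $\NC_k$ is spanned by real vectors indexed by the noncrossing partitions of $k$ points \cite{B1}.
\item[(F4)] No quantum group lies strictly between $S_5$ and the quantum permutation group $S_5^+$ \cite[Theorem 7.10]{B2}. For $n\ge6$, the quantum group $S_n^+$ is topologically generated by $S_n$ and $S_{n-1}^+$ \cite{BCF}.
\end{itemize}

Let $\pi_{\rm reg}$ be the regular representation of $\Lambda$. Then $u(\pi_{\rm reg})$ defines a nonclassical quantum subgroup of $S_5^+$. By (F4), a vector fixed by $u(\pi_{\rm reg})$ and by all permutation matrices lies in $\NC_k$.

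We now choose the data for our tower. Let $X_m=\{0,1\}$ for odd $m$ and $X_m=\{0\}$ for even $m$. Starting with $D_0=1$, choose a prime $d_m^0>4D_{m-1}^5$. For odd $m$, also choose a prime $d_m^1$ with $2d_m^0<d_m^1<4d_m^0$. Let $K_m^s$ be the space of $\pi_{d_m^s}$ and put
\[
K_m=\bigoplus_{s\in X_m}K_m^s,\qquad D_m=D_{m-1}\dim K_m,\qquad
\mu_m(s)=\frac{d_m^s}{\dim K_m}.
\]
Let $z_m^s$ be the projection onto $K_m^s$.

Choose permutations $\sigma_m\in S_n$ such that the sequence $\sigma_1\cdots\sigma_m$, $m\ge0$, has period $n!$ and runs through $S_n$. Define magic unitaries by
\[
(u_m^s)_{ib}=u(\pi_{d_m^s})_{i,\sigma_m(b)},\qquad u_m=\bigoplus_su_m^s.
\]
Finally, choose $g_m\in G$ so that each element of $G$ occurs for infinitely many odd $m$.

We put
\[
B_m=\End(K_1\otimes\cdots\otimes K_m),\quad
\cN_m=B_m\otimes L^\infty(Y),\quad \cM_m=\C^n\otimes\cN_m,
\]
with the trace $\Tr$ given by $\eta$, the normalized trace on $B_m$ and the uniform state on $\C^n$. Let $q_1^m,\dots,q_n^m\in\cM_m$ be the minimal projections of $\C^n$. We embed $\cM_{m-1}$ into $\cM_m$ by
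\begin{equation}\label{emb}
b\otimes f\mapsto\sum_sb\otimes z_m^s\otimes f(\,\cdot-sg_m),\qquad
q_i^{m-1}\mapsto\sum_jq_j^m(u_m)_{ij},
\end{equation}
where $b\in B_{m-1}$ and $f\in L^\infty(Y)$. This is a unital homomorphism, since the entries of $u_m$ commute with the image of $\cN_{m-1}$. It preserves the traces and is compatible with the expectations $\cM_m\to\cN_m$.

Let $\cN\subset\cM$ be the inductive limit with respect to $\Tr$, and let $E:\cM\to\cN$ be the trace preserving expectation. Both algebras are hyperfinite. We have $q_j^m=\sum_iq_i^{m-1}(u_m)_{ij}$, so $\{\sqrt n\,q_i^m\}_i$ is an orthonormal basis of $\cM$ over $\cN$ in the sense of \cite{PP} for every $m$. We write $p_i=q_i^0$. We fix a projection $e\in\cN_0$ of trace $1$ and put
\[
N=e\cN e\subset M=e\cM e.
\]

For $x\in X=\prod_mX_m$, we can repeat this construction with $Y$ replaced by a point and $(K_m,u_m)$ by $(K_m^{x_m},u_m^{x_m})$. We denote the resulting inclusion by $Q_x\subset P_x$. It is the limit of inclusions $B_m(x)\subset\C^n\otimes B_m(x)$, where $B_m(x)$ is a matrix algebra of size $D_m(x)=\prod_{j\le m}d_j^{x_j}$.

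\begin{lemma}\label{LTL}
The algebras $\cN,\cM$ are II$_\infty$ factors. The inclusions $N\subset M$ and $Q_x\subset P_x$ are hyperfinite II$_1$ subfactors with index $n$ and principal graph $A_\infty$.
\end{lemma}

\begin{proof}
We treat $\cN\subset\cM$; the proof for $Q_x\subset P_x$ is the same with $Y$ a point. For $k\ge0$, consider the elements $\xi$ of the $k$-fold relative tensor power $\cM\otimes_\cN\cdots\otimes_\cN\cM$ which commute with $\cN$. They form the center of $\cN$ for $k=0$, the algebra $\cN'\cap\cM$ for $k=1$, and the higher relative commutants for larger $k$. It suffices to embed this space linearly into $\NC_k$. Indeed, this gives factoriality, and by (F3) it bounds the dimensions by the Catalan numbers, which the Jones projections already attain.

For each $m$, expand $\xi=\sum_b(q_{b_1}^m\otimes\cdots\otimes q_{b_k}^m)\xi_b^m$ with $\xi_b^m\in\cN$. Then $\xi_b^m$ commutes with $\cN_m$, and (\ref{emb}) gives
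\begin{equation}\label{xi}
\xi_b^m=\sum_i(u_m)_{ib}\xi_i^{m-1},\qquad
\xi_i^{m-1}=\sum_b(u_m)_{ib}^*\xi_b^m.
\end{equation}
The expectations of the $\xi_b^m$ onto $\cN_m$ are central in $\cN_m$. They define functions $f_m:Y\to(\C^n)^{\otimes k}$, bounded uniformly in $m$, with
\begin{equation}\label{harm}
f_{m-1}(y)=\sum_s\mu_m(s)T_m^sf_m(y+sg_m),\qquad
(T_m^s)_{ib}=\tr((u_m^s)_{ib}^*).
\end{equation}
Each $T_m^s$ is a contraction fixing $\NC_k$ pointwise, so it preserves $\NC_k^\perp$.

Let $R_\sigma$ be the diagonal action of $\sigma\in S_n$. Since $\tr\circ\pi_p$ converges to the canonical trace, we have $\max_s\|T_m^s-\Pi R_{\sigma_m}\|\to0$. Here $\Pi$ is the complex conjugate of the orthogonal projection onto the vectors fixed by $u(\pi_{\rm reg})$. The product of the operators $\Pi R_{\sigma_m}$ over $1\le m\le n!$ is a product of all the projections $R_\sigma\Pi R_\sigma^{-1}$.

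The character $\gamma_2\mapsto-1$, $\gamma_3\mapsto1$ shows that the range of $\Pi$ is fixed by the transposition $(1\,2)$. A vector in the ranges of all these projections is thus fixed by $S_n$, and so it lies in $\NC_k$. Their product therefore has norm less than $1$ on $\NC_k^\perp$. Iterating (\ref{harm}), we see that every $f_m$ takes values in $\NC_k$.

For $l>m$, the value $f_m(y)$ is now the mean of $f_l(y+\sum_{m<j\le l}x_jg_j)$, where the $x_j$ are independent with laws $\mu_j$. Let $g\in G$. The sum of those $x_j$ with $j$ odd and $g_j=g$ is a sum of more and more Bernoulli variables with parameters in $(2/3,4/5)$. Its law is unimodal with largest atom tending to $0$, so it becomes shift invariant in total variation as $l\to\infty$. Hence $f_m$ is $g$-invariant. By Lemma \ref{LY} (1) and (\ref{harm}), all $f_m$ are equal to a single constant in $\NC_k$.

If this constant is $0$, then (\ref{xi}) shows that $\xi_i^0$ has expectation $0$ onto every $\cN_m$, and so $\xi=0$.
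\end{proof}

The next estimate is the source of all the rigidity we need. We put $c=\kappa/12$.

\begin{lemma}\label{LE}
Let $(K,u)$ be $(K_m,u_m)$ or $(K_m^s,u_m^s)$, and let $\Sigma\subset\End(K)$ be the orthogonal complement of the commutant of $\Lambda$. Let $w$ be a magic unitary on a space $W$ with $\dim W\le D_{m-1}$, and let $a$ be the restriction of $\Ad(w*u)$ to $\End(W)\otimes\Sigma$. For every magic unitary $b$ on a Hilbert space $\mathcal H$ and every $T:\mathcal H\to\End(W)\otimes\Sigma$ of rank at most $D_{m-1}^3$, we have
\[
\sum_{i,j}\|a_{ij}T-Tb_{ij}\|_\HS^2\ge c\|T\|_\HS^2.
\]
\end{lemma}

\begin{proof}
Write $\mathcal E$ for the left hand side. We have
\[
\mathcal E=2n\|T\|_\HS^2-2\Big\langle\sum_{i,j}a_{ij}Tb_{ij},T\Big\rangle.
\]
Regard $T$ as a vector in $\Sigma\otimes(\End(W)\otimes\overline{\mathcal H})$ and put $v=\Ad(u)|_\Sigma$. By (\ref{Ad}), the operator $T\mapsto\sum a_{ij}Tb_{ij}$ becomes $\sum_{k,l}v_{kl}\otimes\overline{b'_{kl}}$, where
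\[
\overline{b'_{kl}}(y\otimes\bar\xi)=\sum_{i,j}w_{ik}yw_{jl}\otimes\overline{b_{ij}\xi}.
\]
The matrix $b'$ is again a magic unitary. Thus $T$ corresponds to an operator $T'$ with values in $\Sigma$, of rank at most $D_{m-1}^5$, such that
\[
\|T'\|_\HS=\|T\|_\HS,\qquad
\mathcal E=\sum_{k,l}\|v_{kl}T'-T'b'_{kl}\|_\HS^2.
\]

Put $S=|T'^*|$. We apply the inequality $\||A|-|B|\|_\HS\le\sqrt2\|A-B\|_\HS$ of \cite{AY} to the adjoints of $T'$ and $(1-2v_{kl})T'(1-2b'_{kl})$. This gives $\sum_{k,l}\|[v_{kl},S]\|_\HS^2\le2\mathcal E$.

Permuting the columns of $u$ does not change $\Ad(u)$. Hence $v=u(\rho)$, where $\rho$ is the conjugation action of $\Lambda$ on $\Sigma$. Each $\rho(\gamma_j)$ is a combination, with coefficients of modulus $1$, of $j$ entries in the corresponding block of $v$. So
\[
\sum_{j=2,3}\|[\rho(\gamma_j),S]\|_\HS^2\le6\mathcal E.
\]
Let $S_0$ be the orthogonal projection of $S$ onto the commutant of $\rho$. By (F1), we have $\|S-S_0\|_\HS^2\le6\mathcal E/\kappa$.

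The representation $\rho$ has no invariant vectors, and it factors through the quotient $\prod_sPSL_2(\mathbb F_{d_m^s})$ of $\Lambda$. By (F2), each eigenvalue of $S_0$ has multiplicity at least $(d_m^0-1)/2\ge2D_{m-1}^5$. With $\|\cdot\|_1$ the trace norm, we get
\[
\|S_0\|_\HS^2=\langle S,S_0\rangle\le\|S\|_1\|S_0\|
\le D_{m-1}^{5/2}\|S\|_\HS\,(2D_{m-1}^5)^{-1/2}\|S_0\|_\HS.
\]
Thus $\|S_0\|_\HS^2\le\|S\|_\HS^2/2$, and $\|T\|_\HS^2/2\le6\mathcal E/\kappa$.
\end{proof}

We define operators on $L^2(\cN)$ by $\cU_{ij}(y)=nE(p_iyp_j)$. On $L^2(\cN_m)$, the matrix $\cU$ acts as $\Ad(u_1*\cdots*u_m)\otimes1$, so it is a magic unitary. We use the same notation for $Q_x\subset P_x$.

\begin{lemma}\label{LR}
Let $r\in Q_x$ and $r'\in Q_{x'}$ be nonzero projections such that $rQ_xr\subset rP_xr$ is isomorphic to $r'Q_{x'}r'\subset r'P_{x'}r'$. Then for all large $m$, we have $x_m=x'_m$ and $\tr(r)D_m(x)=\tr(r')D_m(x')$.
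\end{lemma}

\begin{proof}
Put $s=\tr(r')/\tr(r)$. The isomorphism extends to an isomorphism $\theta:P_x\otimes B(\ell^2)\to P_{x'}\otimes B(\ell^2)$ which matches the subfactors and multiplies the trace by $s$. Put
\[
\mathcal A_m=\theta(B_m(x)\otimes B(\ell^2)),\qquad
\mathcal B_m=\theta(\C^n\otimes B_m(x)\otimes B(\ell^2)).
\]
These increase to $Q_{x'}\otimes B(\ell^2)$ and $P_{x'}\otimes B(\ell^2)$, and $E(\mathcal B_m)=\mathcal A_m$. Here and below, $E$, $p_i$ and $\cU$ are those of $Q_{x'}\subset P_{x'}$, tensored with the identity.

Let $f=1\otimes e_{11}$. Choose projections $f_m\in\mathcal A_m$ with $\|f_m-f\|_2\to0$, and self-adjoint contractions $p_{i,m}\in f_m\mathcal B_mf_m$ with $\|p_{i,m}-p_if\|_2\to0$. Then $V_m=f_m\mathcal A_mf_m$ is a full matrix algebra with
\begin{equation}\label{dim}
\dim V_m=(1+o(1))D_m(x)^2/s^2.
\end{equation}
For a unitary $y\in V_m$, the element $nE(p_{i,m}yp_{j,m})$ lies in $V_m$. It is within $o(1)$ of $\cU_{ij}(y)$ in $\|\cdot\|_2$, and $\|y-fyf\|_2=o(1)$, both uniformly in $y$.

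Let $\Pi_m$ be the orthogonal projection of $L^2(Q_{x'}\otimes B(\ell^2))$ onto $V_m$. Let $T_m$ be $\Pi_m$ followed by the projection $y\mapsto fyf$ onto $L^2(Q_{x'})$; the latter projection commutes with $\cU$. Summing over an orthogonal basis of $V_m$ consisting of unitaries, we get $\|(1-\Pi_m)\cU_{ij}\Pi_m\|_\HS^2=o(\dim V_m)$. Since $\cU_{ij}$ is self-adjoint, we obtain
\[
\sum_{i,j}\|\cU_{ij}T_m-T_m\cU_{ij}\|_\HS^2=o(\dim V_m),\qquad
\|T_m\|_\HS^2=(1+o(1))\dim V_m.
\]

The space $L^2(Q_{x'})$ is the direct sum of the $\cU$-invariant subspaces $B_m(x')$ and $B_j(x')\ominus B_{j-1}(x')$, $j>m$. For large $m$, the rank of $T_m$ is at most $D_m^3$ by (\ref{dim}). Lemma \ref{LE} then applies to the component of $T_m$ in each summand with $j>m$. Adding these estimates, we find that these components contribute $o(\dim V_m)$ to $\|T_m\|_\HS^2$. The remaining component is a contraction into $B_m(x')$, so it contributes at most $D_m(x')^2$. Hence
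\[
\limsup_m\frac{D_m(x)}{sD_m(x')}\le1.
\]
Exchanging $x$ and $x'$ shows that this ratio converges to $1$. It changes by a factor larger than $2$ or smaller than $1/2$ whenever $x_m\ne x'_m$, and it does not change otherwise. Both assertions follow.
\end{proof}

\section{A trace scaling automorphism and the relative fundamental group}

Let $C\subset\cN$ be the abelian algebra generated by $\cN_0$ and all $z_m^s$. It is $L^\infty(Z)$, where $Z=X\times Y$ has the measure $(\bigotimes_m\mu_m)\otimes\eta$. Let $Z_m=(\prod_{j>m}X_j)\times Y$, with the analogous product measure $\nu_m$. Consider the finite-to-one map
\[
Z\to Z_m,\qquad(x,y)\mapsto\Big((x_j)_{j>m},\ y+\sum_{j\le m}x_jg_j\Big).
\]
The corresponding subalgebra $C_m\subset C$ is generated by the center of $\cN_m$ and the $z_j^s$ with $j>m$. It commutes with $\cM_m$.

For a word $\alpha\in X_1\times\cdots\times X_m$, put $z_\alpha=z_1^{\alpha_1}\cdots z_m^{\alpha_m}$ and $D(\alpha)=\prod_{j\le m}d_j^{\alpha_j}$. The above map identifies the cylinder of $\alpha$ in $Z$ with $Z_m$, and the measure on this cylinder with $(D(\alpha)/D_m)\nu_m$.

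We call two points of $Z$ \emph{equivalent} if they have the same image in some $Z_m$. This relation is ergodic, since an invariant function commutes with every $\cM_m$. Each vector of $L^2(\cN)$ has a joint spectral measure on $Z\times Z$ for the left and right actions of $C$. This measure is carried by the equivalent pairs, since this is so for vectors in $L^2(\cN_m)$.

The expectation onto $C'\cap\cM$ sends $y\in\cM_m$ to $\sum_\alpha z_\alpha yz_\alpha$. So $C'\cap\cM$ is the limit of these block diagonal parts, and
\begin{equation}\label{int}
(C'\cap\cN\subset C'\cap\cM)=\int_Z^\oplus(Q_x\subset P_x).
\end{equation}
In the same way, $C_m'\cap\cN$ is the direct integral over $Z_m$ of the factors $B_m\otimes\bigotimes_{j>m}\End(K_j^{x_j})$. Its center is thus $C_m$.

Let $\Sigma_m$ be the space $\Sigma$ of Lemma \ref{LE} for $K_m$. The algebras $B_m\otimes C_m$ increase from $C$ to $\cN$, so we have
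\[
L^2(\cN)=L^2(C)\oplus\bigoplus_{m\ge1}B_{m-1}\otimes\Sigma_m\otimes L^2(C_m).
\]
On the $m$th summand, $\cU$ acts as $\Ad(u_1*\cdots*u_m)\otimes1$. We expand in an orthonormal basis of $L^2(C_m)$ and apply Lemma \ref{LE} with $\mathcal H=\C$ and $b_{ij}=\delta_{ij}$. This gives, for $y\in L^2(\cN)$,
\begin{equation}\label{gap}
c\|y-E_C(y)\|_2^2\le\sum_{i,j}\|\cU_{ij}(y)-\delta_{ij}y\|_2^2
=n\sum_i\|[p_i,y]\|_2^2.
\end{equation}
We combine this inequality with Popa's intertwining argument \cite[Section 2]{P2}.

\begin{lemma}\label{LI}
Let $\theta$ be an automorphism of $\cM$ with $\theta(\cN)=\cN$. After composing $\theta$ with conjugation by a unitary of $\cN$, the following holds. There are nonzero finite projections $r,r'\in C'\cap\cN$, with supports $U,U'\subset Z$, and a nonsingular isomorphism $\varphi:U\to U'$ such that
\[
\theta(fr)=(f\circ\varphi^{-1})r',\qquad f\in L^\infty(U).
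\]
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, choose $m$ such that each $ep_i$ is within $\varepsilon$ of $\theta(\cM_m)$ in $\|\cdot\|_2$. For a unitary $a\in\theta(C_m)$, we then have $\|[p_i,eae]\|_2\le2\varepsilon$ and $\|eae\|_2\ge1-2n\varepsilon$. If $\varepsilon$ is small, (\ref{gap}) gives $\|E_C(eae)\|_2\ge1/2$ for all such $a$.

In the basic construction $\langle\cN,e_C\rangle$, the projection $ee_C$ has trace $1$. Its inner product with $aee_Ca^*$ is $\|E_C(eae)\|_2^2\ge1/4$. The element of minimal 2-norm in the closed convex hull of these conjugates is therefore nonzero, and it commutes with $\theta(C_m)$. One of its spectral projections gives a nonzero $\theta(C_m)$-$C$ subbimodule $\mathcal H_0\subset L^2(\cN)$ whose fibers over $C$ are finite dimensional almost everywhere.

Now consider joint spectral measures on $Z\times Z$ for the left action of $C$ through $\theta$ and the usual right action. Let $\mathcal H_1$ be the closed subspace of vectors whose measure is carried by a Borel set with countable fibers over the second coordinate. As $Z\to Z_l$ is finite-to-one, we get the same subspace if we replace $C$ by $C_l$ on either side. Hence $\mathcal H_0\subset\mathcal H_1$. For the same reason, $\mathcal H_1$ is invariant under $\theta(\cN_l)$ on the left and $\cN_l$ on the right, for every $l$. Since $\cN$ is a factor, $\mathcal H_1=L^2(\cN)$.

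The same argument for $\theta^{-1}$, followed by applying $\theta$ and taking adjoints, gives countable fibers over the first coordinate. By the Lusin--Novikov theorem, a Borel set with countable fibers in both directions is a countable union of graphs of Borel injections. Some $\xi\ne0$ thus has its measure on the graph of one injection $\varphi:U\to U'$. Both marginals are absolutely continuous, so we may shrink $U$ to make $\varphi$ nonsingular. We then have $\theta(f)\xi=\xi(f\circ\varphi^{-1})$.

The polar part of $\xi$, cut by a nonzero finite spectral projection of $|\xi|$, is a partial isometry $v\in\cN$ satisfying the same relation. Moreover, $vv^*$ commutes with $\theta(C)$ and $v^*v$ commutes with $C$. Put $r=\theta^{-1}(vv^*)$ and $r'=v^*v$, and shrink $U,U'$ to their supports. Extending $v$ to a unitary $w\in\cN$ and replacing $\theta$ by $w^*\theta(\cdot)w$ completes the proof.
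\end{proof}

We can now determine the relative fundamental groups.

\begin{theorem}\label{MT}
Let $n\ge5$ be an integer. A subgroup $F\subset\R_+$ is the relative fundamental group of a hyperfinite II$_1$ subfactor with index $n$ and principal graph $A_\infty$ if and only if $F$ is Polishable.
\end{theorem}

\begin{proof}
For any subfactor $Q\subset P$ with separable predual, consider the automorphisms of $P\otimes B(\ell^2)$ preserving $Q\otimes B(\ell^2)$. They form a Polish group. The trace scaling factor is a continuous homomorphism from this group onto $\cF(Q\subset P)\subset\R_+$, and the quotient topology makes the image Polishable. This is the argument for factors in \cite{PV}.

Conversely, let $F$ be Polishable and let $N\subset M$ be as above. Since $\cN\subset\cM$ is isomorphic to $N\otimes B(\ell^2)\subset M\otimes B(\ell^2)$, it remains to compute the scaling factors of its automorphisms.

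Translation by $a\in H$ commutes with $G$. It therefore acts on the tensor factors $L^\infty(Y)$ of all $\cM_m$, compatibly with (\ref{emb}). It scales the trace, so it extends to an automorphism of $\cN\subset\cM$. Lemma \ref{LY} (2) gives $F\subset\cF(N\subset M)$.

Now let $\theta$ be an automorphism of $\cN\subset\cM$ with $\Tr\circ\theta=t\,\Tr$. We may assume the conclusion of Lemma \ref{LI}. Then $\theta$ carries the reduction of (\ref{int}) by $r$ onto its reduction by $r'$. This isomorphism induces $\varphi$ on the centers, so it disintegrates into isomorphisms from the fiber at $z$, reduced by $r_z$, onto the fiber at $\varphi(z)$, reduced by $r'_{\varphi(z)}$.

We apply Lemma \ref{LR} to almost every $z\in U$. There are only countably many pairs of words, so we may shrink $U$, cutting $r$ and $r'$ accordingly, and assume the following. There are words $\alpha,\beta$ of the same length $m$ such that $U$ and $U'$ lie in their respective cylinders, $\varphi$ does not change $x_j$ for $j>m$, and
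\begin{equation}\label{size}
\tr(r_z)D(\alpha)=\tr(r'_{\varphi(z)})D(\beta),\qquad z\in U.
\end{equation}

We identify both cylinders with $Z_m$, and write $h(z)>0$ for the number in (\ref{size}). For measurable $A\subset U$, the equality $\Tr(\theta(1_Ar))=t\,\Tr(1_Ar)$ reads
\[
\int_{\varphi(A)}h\circ\varphi^{-1}\,d\nu_m=t\int_Ah\,d\nu_m.
\]
Hence $\varphi$ multiplies $\nu_m$ by $t$. In the coordinates of $Z_m$, it has the form
\[
\varphi(x,y)=(x,\ y+a(x,y)),\qquad a(x,y)\in\Z^\N.
\]

We claim that $\varphi$ sends almost all equivalent pairs in $U$ to equivalent pairs. If not, there are $l>m$, words $\alpha_1,\alpha_2$ of length $l$ and a non-null set $A\subset Z_l$ with the following property. Over each point of $A$, the two points in the cylinders of $\alpha_1$ and $\alpha_2$ lie in $U$ and have inequivalent images. The projections $rz_{\alpha_1}1_A$ and $rz_{\alpha_2}1_A$ both have central support $1_A$ in $C_l'\cap\cN$. So there is a nonzero element
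\[
v\in rz_{\alpha_1}1_A\,(C_l'\cap\cN)\,rz_{\alpha_2}1_A.
\]
Its $C$-$C$ spectral measure is carried by these pairs of points. That of $\theta(v)$ is then carried by their images, which are inequivalent. This is impossible for a nonzero vector of $L^2(\cN)$, and the claim follows.

Two points $(x,y)$ and $(\tilde x,\tilde y)$ of $Z_m$ are equivalent exactly when $x$ and $\tilde x$ eventually agree and $\tilde y-y=\sum_{j>m}(x_j-\tilde x_j)g_j$. The claim thus shows that $a(x,y)=a(\tilde x,\tilde y)$ for almost all equivalent pairs in $U$. By ergodicity, $a(x,y)$ is a constant $a\in\Z^\N$.

Both $U$ and $U'$ are non-null, so $Y\cap(Y-a)$ and $Y\cap(Y+a)$ have positive measure. Lemma \ref{LY} (3) gives $a\in H$. By Lemma \ref{LY} (2), $\varphi$ multiplies $\nu_m$ by $e^{\chi(a)}$. We conclude that $t=e^{\chi(a)}\in F$.
\end{proof}

For real indices, we use the theorem of Bisch and Nicoara that a hyperfinite subfactor with principal graph $A_\infty$ exists at every index at least $20$ \cite[Theorem 9.1]{BN}.

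\begin{theorem}\label{RT}
Let $\lambda\ge100$ be real. A subgroup $F\subset\R_+$ is the relative fundamental group of an irreducible hyperfinite II$_1$ subfactor of index $\lambda$ if and only if $F$ is Polishable.
\end{theorem}

\begin{proof}
Necessity was shown above. Let $F$ be Polishable and take $\cN\subset\cM$ with $n=5$. We have $\cN=R_1\otimes\cN_\odd$, where $R_1=\bigotimes_{m\ \mathrm{even}}\End(K_m)$, and the factor $\cN_\odd$ is generated by $\cN_0$ and the $\End(K_m)$ with $m$ odd. Choose $R_0\subset R_1$ with index $\lambda/5$ and principal graph $A_\infty$. Put
\[
\mathcal Q=R_0\otimes\cN_\odd,\qquad Q=e\mathcal Qe,\qquad N_\odd=e\cN_\odd e.
\]
Then $Q\subset N\subset M$ and $[M:Q]=\lambda$.

The $N$-$N$ bimodule $\mathcal W=L^2(M)\ominus L^2(N)$ is irreducible by Lemma \ref{LTL}. We claim that it does not embed into $\mathcal H\otimes L^2(N_\odd)$ for any $R_1$-$R_1$ bimodule $\mathcal H$. Otherwise $L^2(M)$ would also embed into a bimodule of this form, and every bounded central sequence of $N_\odd$ would be central in $M$. For odd $m$, take a block diagonal unitary $y_m\in\End(K_m)$ with trace zero on each block. Then $(y_me)$ is central in $N_\odd$ and $E_C(y_me)=0$, which contradicts (\ref{gap}).

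As a $Q$-$Q$ bimodule, $L^2(N)=L^2(Q)\oplus\mathcal V$ with $\mathcal V$ irreducible and nontrivial. Both summands are tensor products of an $R_0$-$R_0$ bimodule with $L^2(N_\odd)$. By the claim and Frobenius reciprocity, neither occurs in $\mathcal W$. So each occurs exactly once in $L^2(M)$. In particular, $Q\subset M$ is irreducible.

Let $\theta$ be an automorphism of $\mathcal Q\subset\cM$ and put $\tilde N=e\theta(\cN)e$. This is an intermediate subfactor with $[\tilde N:Q]=\lambda/5$, and $L^2(\tilde N)\ominus L^2(Q)$ is irreducible. This bimodule is therefore either equal or orthogonal to $\mathcal V$. In the orthogonal case, $E_N$ and $E_Q$ agree on $\tilde N$. An orthonormal basis of $\tilde N$ over $Q$ is then orthonormal over $N$, which gives the contradiction $\lambda/5\le[M:N]=5$.

Hence $\tilde N=N$ and $\theta(\cN)=\cN$, so $\cF(Q\subset M)\subset F$ by the proof of Theorem \ref{MT}. The automorphisms given by $H$ fix $R_1$ pointwise and preserve $\cN_\odd$. They thus preserve $\mathcal Q$, and we have equality.
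\end{proof}

\begin{remark}
The subfactors in Theorem \ref{RT} have an intermediate subfactor, so their principal graphs are not $A_\infty$. We do not know whether Theorem \ref{MT} extends to non-integer indices.
\end{remark}

\begin{example}
Every countable subgroup $F\subset\R_+$ is Polishable with the discrete topology. The amplifications of the corresponding subfactor in Theorem \ref{MT} then fall into a continuum of isomorphism classes, indexed by $\R_+/F$. All of them have the same standard invariant and, by \cite[Proposition 2.3]{BN}, the same central sequence angles.
\end{example}

\begin{example}
For any sequence of integers $(n_k)$, the group
\[
\{t\in\R_+\mid\mathrm{dist}(n_k\log t,\Z)\to0\}
\]
occurs, since it is isomorphic to a closed subgroup of $\R\times c_0(\R/\Z)$. By a theorem of Hjorth \cite{H}, the group $\R$ has Polishable subgroups of arbitrarily high Borel rank. So the Borel ranks of the relative fundamental groups of hyperfinite subfactors are unbounded, already at index $5$.
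\end{example}

\end{document}
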